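\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\setlist[enumerate]{label=(\arabic*)}
\newcommand{\LOCAL}{\textsf{LOCAL}}
\DeclareMathOperator{\poly}{poly}

\title{\bfseries\boldmath Distributed $\Delta$-Coloring in
$O(\Delta^{\varepsilon}+\log_\Delta\log n)$ Rounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every constant $\varepsilon>0$, we show that graphs of maximum degree
$\Delta\ge3$ without a $(\Delta+1)$-clique can be $\Delta$-colored in
$O(\Delta^\varepsilon+\log_\Delta\log n)$ randomized rounds and in
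$O(\Delta^\varepsilon+\log_\Delta n)$ deterministic rounds of the \LOCAL{}
model. In both bounds, the second term matches a known lower bound. The
deterministic complexity is therefore $\Theta(\log_\Delta n)$ for all
$\Delta\le\poly\log n$, and the randomized complexity is
$\Theta(\log_\Delta\log n)$ for all $\Delta\le\poly\log\log n$. We also give a
randomized algorithm with round complexity
$2^{O((\log\log\Delta)^2)}+O(\log\log n/\log\log\Delta)$, and its deterministic
counterpart. The upper bounds extend to $(\deg+1)$-list coloring with
$\poly(\Delta)$ possible colors.
\end{abstract}

\section{Introduction and Related Work}

This paper gives faster distributed algorithms for $\Delta$-coloring. They
determine its deterministic complexity, up to a constant factor, for every
polylogarithmic maximum degree. We first fix the model and review what is known.

\paragraph{The \LOCAL{} model \cite{Lin92}.}
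The network is an $n$-node graph $G=(V,E)$ of maximum degree $\Delta$. Nodes
know $n$ and $\Delta$ and have unique $O(\log n)$-bit identifiers. In a round,
every node exchanges messages with its neighbors. Neither message size nor local
computation is restricted. A randomized algorithm must succeed with high
probability (w.h.p.), that is, with probability $1-1/\poly(n)$. Logarithms
without a stated base are binary.

\subsection{Background and State of the Art}

By Brooks' theorem \cite{Bro41}, a graph of maximum degree $\Delta\ge3$ is
$\Delta$-colorable unless it contains $K_{\Delta+1}$. Whenever we speak of
$\Delta$-coloring, we assume that $\Delta\ge3$ and that this clique is absent.
The problem requires $\Omega(\log_\Delta\log n)$ randomized rounds and
$\Omega(\log_\Delta n)$ deterministic rounds \cite{BFH16,CKP19}.

\paragraph{Algorithms for $\Delta$-coloring.}
Panconesi and Srinivasan \cite{PS95} obtained the randomized bound
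$O(\log^3n/\log\Delta)$. Ghaffari, Hirvonen, Kuhn, and Maus \cite{GHKM} improved
it to
\[
 O\bigl(\sqrt{\Delta\log\Delta}\cdot\log^*\Delta\cdot\log^2\log n\bigr),
\]
and to $O(\log\Delta)+2^{O(\sqrt{\log\log n})}$ for $\Delta\ge4$. Fischer,
Halld\'orsson, and Maus \cite{FHM23} achieved $\poly\log\log n$ rounds for all
degrees, and $O(\log^*n)$ rounds for $\Delta=\omega(\log^{21}n)$. For smaller
degrees, the best published bounds are due to Bourreau, Brandt, and Nolin
\cite{BBN26}, following their earlier work \cite{BBN25}. They reduce the problem
to maximal independent set (MIS) in graphs of degree $\poly(\Delta)$ and obtain
the randomized bounds
\[
 \widetilde O(\log^{5/3}\log n),\qquad
 O(\log^2\Delta\cdot\log\log n),\qquad
 O(\poly(\Delta)+\log_\Delta\log n).
\]
Their deterministic bounds are the same with $n$ in place of $\log n$. The
polynomial in the third bound is at least linear. Thus the deterministic version
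of that bound is tight only for sublogarithmic degrees.

\paragraph{The list coloring bottleneck.}
These algorithms repeatedly solve \emph{$(\deg+1)$-list coloring}, in which each
node chooses from a list that is longer than its degree. With $\poly(\Delta)$
possible colors, this takes $O(\sqrt{\Delta\log\Delta}+\log^*n)$ deterministic
rounds \cite{FHK16,MT20}. With $O(\Delta)$ possible colors, it takes
$O(\sqrt\Delta+\log^*n)$ rounds \cite{FK26}. Other known bounds are
$O(\log^2\Delta\cdot\log n)$ \cite{GK21} and $\widetilde O(\log^{5/3}n)$
\cite{GG24}. For $\Delta=\log^{10}n$, for instance, the best of these is
$O(\log n\cdot\log^2\log n)$, while the lower bound for $\Delta$-coloring is
$\Omega(\log n/\log\log n)$.

\subsection{Our Results}

Our first result has the optimal dependence on $n$ for every degree. Its
remaining term is an arbitrarily small power of $\Delta$.

\begin{theorem}\label{thm:main}
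For every constant $\varepsilon>0$, a $\Delta$-coloring can be computed in
$O(\Delta^\varepsilon+\log_\Delta\log n)$ rounds, w.h.p.
\end{theorem}

\begin{corollary}\label{cor:tight}
For every constant $c$ and all $3\le\Delta\le(\log\log n)^c$, the randomized
complexity of $\Delta$-coloring is $\Theta(\log_\Delta\log n)$.
\end{corollary}

Our second result makes the additive term quasi-polynomial in $\log\Delta$ and
keeps the other term within $O(\log\log n)$.

\begin{theorem}\label{thm:large}
A $\Delta$-coloring can be computed in
$2^{O((\log\log\Delta)^2)}+O(\log\log n/\log\log\Delta)$ rounds, w.h.p.
\end{theorem}

Both results have deterministic counterparts.

\begin{theorem}[Deterministic $\Delta$-coloring]\label{thm:det}
A $\Delta$-coloring can be computed deterministically in
$O(\Delta^\varepsilon+\log_\Delta n)$ rounds for every constant
$\varepsilon>0$, and also in
$2^{O((\log\log\Delta)^2)}+O(\log n/\log\log\Delta)$ rounds. For every constant
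$c$ and all $3\le\Delta\le\log^cn$, the deterministic complexity is
$\Theta(\log_\Delta n)$.
\end{theorem}

All these upper bounds are cases of one trade-off.

\begin{theorem}[Trade-off]\label{thm:tradeoff}
Let $\Delta\ge3$, let $2\le k\le\Delta$ be an integer, and let
$m=\lceil\log_k\Delta\rceil$. Consider the following problems, with lists drawn
from a known set of $\poly(\Delta)$ colors:
\begin{enumerate}
\item $(\deg+1)$-list coloring;
\item coloring a $K_{\Delta+1}$-free graph from lists of size $\Delta$.
\end{enumerate}
Each can be solved in $\Gamma+O(\log_kn)$ deterministic rounds, and in
$\Gamma+O(\log_k\log n)$ rounds w.h.p., where
\[
 \Gamma=(k\log\Delta)^{O(\log 2m)}.
\]
\end{theorem}

In particular, problem (1) takes $O(\log n/\log\log n)$ deterministic rounds for
all $\Delta\le\poly\log n$; for $\Delta\le\log n$ use \cite{MT20}.

We do not settle the complexity for all degrees. For large $\Delta$ the term
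$\Gamma$ dominates, and the bounds of \cite{BBN26,FHM23} remain better.

\subsection{Our Methods}

The main work is a new list coloring algorithm. A greedy sweep can split a graph
into classes of small \emph{density}. To split these classes again, one would
like them to have small \emph{maximum degree}. Barenboim and Elkin
\cite{BE10,BE11} peel a sparse graph into $O(\log n)$ layers of small degree and
process the layers in sequence. This multiplies the cost of a sweep by the
number of layers.

We compute a layering in which, additionally, every edge spans only $O(m)$
layers (Lemma~\ref{lem:layer}). Taking layer numbers modulo $m+3$ then gives few
classes, each of small maximum degree. These classes receive disjoint palettes
and proceed in parallel. To find the layering, we start every node at the top
and lower the nodes by a monotone rule. Every intermediate state is valid for
the nodes that have left the top, so the process need not converge.

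This lets us compose two splits into about $\sqrt q$ classes to obtain one split
into $q$ classes. The composition wastes a factor $\poly(k,m)$ of the palette.
We recover that factor by activating only a low-degree part of the graph at a
time. A second difficulty is to avoid paying $\log_kn$ rounds in every recursive
call. We therefore track the \emph{rate} at which the number of unfinished nodes
decays. Over the whole recursion, this rate deteriorates only by a constant
factor.

Several ingredients come from earlier work. Recursive splitting of the color
space is due to Kuhn \cite{Kuh20}. Coloring only nodes with long lists in order
to reduce degrees follows Fraigniaud, Heinrich, and Kosowski \cite{FHK16}. Our
use of a short family of hash functions follows Fuchs and Kuhn \cite{FK26}. The
passage from $\Delta$-coloring to list coloring uses the degree-choosable
components, expansion, and $T$-nodes of \cite{GHKM}. It selects $T$-nodes by
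hypergraph sinkless orientation, as in \cite{BBN26}. We give a version of this
reduction that needs only ruling sets in place of MIS.

\subsection{Outline}

Section~\ref{sec:structure} proves the structural lemmas.
Section~\ref{sec:prelim} collects subroutines and introduces decay rates.
Section~\ref{sec:det} presents the deterministic algorithm, and
Section~\ref{sec:rand} the randomized one. Section~\ref{sec:conclusion} states
what remains open.

\section{Colorability and Structural Results}\label{sec:structure}

Fix $k$ and $m$ as in Theorem~\ref{thm:tradeoff}, so that $\Delta\le k^m$. We
write $B(u,t)$ for the set of nodes within distance $t$ of $u$ in $G$. Note that
$|B(u,t)|\le\Delta^{t+1}$.

\subsection{Gallai Trees and Degree Choosability}

A connected graph is a \emph{Gallai tree} if each of its blocks is a clique or
an odd cycle.

\begin{theorem}[\cite{Bor77,ERT79}]\label{thm:gallai}
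A connected graph that is not a Gallai tree can be properly colored from any
lists that satisfy $|L(v)|\ge\deg(v)$ for all $v$.
\end{theorem}

A node $u$ is \emph{$t$-rigid} if $B(u,t)$ induces a Gallai tree and all its
nodes have degree $\Delta$ in $G$. If $u$ is not $t$-rigid, then $B(u,t)$
contains a \emph{sink}. By this we mean a single node of degree less than
$\Delta$, or an induced $2$-connected subgraph that is neither a clique nor an
odd cycle. With lists of size $\Delta$, a sink can be colored regardless of the
colors around it.

\subsection{Expansion around Rigid Nodes}

The next lemma is a form of the expansion results in \cite{GHKM}. We include a
short proof.

\begin{lemma}\label{lem:expand}
Let $G$ be $K_{\Delta+1}$-free and let $u$ be $t$-rigid. Every other node of
$B(u,t)$ has exactly one neighbor closer to $u$, called its parent. The
resulting tree has the following properties.
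\begin{enumerate}
\item A node of depth at most $t-4j$ has at least $\Delta^j$ descendants exactly
$4j$ levels below it.
\item If $w$ has depth between $1$ and $t-2$, then some node $x$, equal to $w$
or to a child of $w$, has two non-adjacent neighbors other than its parent.
\end{enumerate}
\end{lemma}

\begin{proof}
Each block of $G[B(u,t)]$ has a unique node closest to $u$, its \emph{top}.
Every $w\ne u$ is a non-top node of exactly one block $K(w)$. Since $K(w)$ is a
clique or an odd cycle, it contains exactly one neighbor of $w$ that is closer
to $u$. The neighbors of $w$ in other blocks are children of $w$.

Let $s(w)$ be the degree of $w$ in $K(w)$. We have $s(w)\le\Delta-1$, because
$\Delta\ge3$ and $G$ is $K_{\Delta+1}$-free. Hence a node $w\ne u$ of depth less
than $t$ has at least $\Delta-s(w)\ge1$ children.

Let $w$ have depth at most $t-2$ and $c$ children, and let $w'$ be one of them.
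We claim that $s(w')\le c$. If $K(w')$ is a clique, then $w$ is its top and all
its other nodes are children of $w$. Otherwise $K(w')$ is a cycle and $s(w')=2$.
If $w$ is the top of this cycle, it has two children on it. If not, it has the
child $w'$ and $\Delta-2\ge1$ children off the cycle. This proves the claim. So
$w$ has at least $c\max\{1,\Delta-c\}\ge\Delta-1\ge\sqrt\Delta$ grandchildren,
and (1) follows.

For (2), suppose that the neighbors of $w$ other than its parent form a clique.
Let $x$ be a child of $w$, and let $y$ be another member of this clique. Parents
are unique, so $y$ is also a child of $w$. For the same reason, a child $z$ of
$x$ is not adjacent to $y$. Thus $x$ has the required neighbors $y$ and $z$.
\end{proof}

\subsection{Layerings with Short Edges}

For a real number $a>0$, call a graph \emph{$a$-sparse} if every node set $X$
spans at most $a|X|$ edges. Put $P=m+3$.

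\begin{lemma}[Layering Lemma]\label{lem:layer}
Let $F$ be an $a$-sparse graph with $N$ nodes and maximum degree at most
$\Delta$, and let $H\ge1$ be an integer. In $H$ deterministic rounds, all but at
most $3Nk^{-H}$ nodes can be assigned to $P$ classes, each of which induces
maximum degree at most $10k^2a$.
\end{lemma}

\begin{proof}
For $\varphi\colon V(F)\to\{0,\dots,H\}$, define $(T\varphi)(v)$ as the smallest
$j\in\{0,\dots,H-1\}$ such that
\begin{enumerate}[label=(\roman*)]
\item at most $10k^2a$ neighbors $u$ of $v$ have $\varphi(u)\ge j$, and
\item no neighbor $u$ of $v$ has $\varphi(u)\ge j+P$.
\end{enumerate}
If there is no such $j$, set $(T\varphi)(v)=H$. Starting from
$\varphi_0\equiv H$, compute $\varphi_{i+1}=T\varphi_i$ for $H$ rounds. A node
with $\varphi_H(v)<H$ joins class $\varphi_H(v)\bmod P$.

\emph{Degrees.}
The operator $T$ is monotone and $\varphi_1\le\varphi_0$. Hence
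$\varphi_{i+1}\le\varphi_i$ for all $i$. If $\varphi_H(v)=j<H$, then (i) and
(ii) hold for $\varphi_{H-1}$, and therefore also for $\varphi_H$. By (ii),
applied at both ends, the values of two adjacent classified nodes differ by less
than $P$. Adjacent nodes of one class thus have equal values, and (i) gives the
degree bound.

\emph{Unclassified nodes.}
Let $\Psi(\varphi)=\sum_vk^{\varphi(v)}$. We show that every $\varphi$ satisfies
\begin{equation}\label{eq:contract}
 \Psi(T\varphi)\le N+\Psi(\varphi)/k.
\end{equation}
Nodes with $(T\varphi)(v)=0$ contribute at most $N$. If $(T\varphi)(v)=j\ge1$,
then $j-1$ violates (i) or (ii).

Let $V_i=\{u:\varphi(u)\ge i\}$, and let $X_i$ be the set of nodes with more
than $10k^2a$ neighbors in $V_i$. The set $X_i\cup V_i$ spans at least
$5k^2a|X_i|$ edges and at most $a(|X_i|+|V_i|)$ edges. So
$|X_i|\le|V_i|/(4k^2)$. The nodes for which (i) is violated contribute at most
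\[
 \sum_{i\ge0}k^{i+1}|X_i|\le\frac1{4k}\sum_{i\ge0}k^i|V_i|
 \le\frac{\Psi(\varphi)}{2k}.
\]
If (ii) is violated at $v$, then $k^j\le k^{\varphi(u)+1-P}$ for some neighbor
$u$. These nodes contribute at most
$\Delta k^{1-P}\Psi(\varphi)\le\Psi(\varphi)/(2k)$. This proves
\eqref{eq:contract}.

Since $\Psi(\varphi_0)=Nk^H$, we get $\Psi(\varphi_H)\le3N$. Each unclassified
node contributes $k^H$ to this sum.
\end{proof}

\section{Algorithmic Preliminaries and Notation}\label{sec:prelim}

We use the following known deterministic subroutines, and one randomized one.

\begin{lemma}\label{lem:known}
Consider graphs of maximum degree at most $\Delta$.
\begin{enumerate}
\item \emph{\cite{Lin92}} A proper $O(\Delta^2)$-coloring can be computed in
$O(\log^*n)$ rounds.
\item \emph{\cite{Kuh09}} Given such a coloring, a degree bound $d$, and
$D\ge1$, one can assign $O(D^2)$ \emph{labels} in $O(\log^*\Delta)$ rounds so
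that every node has at most $d/D$ neighbors with its own label.
\item \emph{\cite{SEW13}} Given a node set $X$ and an integer $\alpha\ge2$, one
can find an \emph{$\alpha$-ruling subset} $X'\subseteq X$ in
$O(\alpha^2mk+\alpha\log^*n)$ rounds. Its nodes have pairwise distance at least
$\alpha$, and every node of $X$ is within distance $O(\alpha^2m)$ of $X'$.
\item \emph{\cite{BMNSU25}} In a multihypergraph with at most $n$ nodes, minimum
degree $\delta$, and rank at most $r<\delta$, every node can be assigned a
distinct incident hyperedge in $O(\log_{\delta/r}n)$ rounds. If
$\delta>320r\log r$, then $O(\log_{\delta/r}\log n+\log_{\delta/r}\delta)$
rounds suffice w.h.p.
\end{enumerate}
\end{lemma}

To obtain the form in (3), color the graph that joins nodes of $X$ at distance
less than $\alpha$ with $\chi=O(\Delta^{2\alpha})$ colors. On this graph, the
algorithm of \cite{SEW13} finds an independent set within $c$ hops of every node
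in $O(c\chi^{1/c})$ rounds. Take $c=\lceil\log_k\chi\rceil=O(\alpha m)$.

We compute the coloring in (1) once, at the start. The following parameters are
fixed throughout:
\[
 J=\lceil\log m\rceil+2,\qquad I=7J+6,\qquad R=I^2P,\qquad D=32000\,k^2R^2.
\]
We also fix an integer $U_{\min}=O(\log\Delta)$ with $U_{\min}\ge12m$ and
$2^{U_{\min}/6}\ge I^2+2$. All these parameters are $\poly(k\log\Delta)$. We
write $[p]=\{1,\dots,p\}$.

\paragraph{Hashing lists.}
Let $\mathcal C$ be a set of colors. A function $f\colon\mathcal C\to[p]$
\emph{covers} with $X\subseteq\mathcal C$ if $f(X)$ misses at most $p/(4R)$
elements of $[p]$.

\begin{lemma}\label{lem:hash}
For every $p\ge1$, there is a sequence of $O(1+R\log|\mathcal C|)$ functions
$\mathcal C\to[p]$ such that, for every $X\subseteq\mathcal C$ with
$|X|\ge8Rp$, one of them covers with $X$.
\end{lemma}

\begin{proof}
Fix $X$ of size exactly $8Rp$. A uniformly random function fails with
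probability at most $2^p(1-\frac1{4R})^{8Rp}\le e^{-p}$. There are at most
$|\mathcal C|^{8Rp}$ such sets. By a union bound, more than
$8R\ln|\mathcal C|$ independent functions succeed with positive probability.
\end{proof}

All nodes find the same sequence by exhaustive search. The \emph{index} of $X$
is the position of the first function that covers with $X$. When $X$ shrinks,
its index cannot decrease.

\paragraph{Decay rates.}
In our subroutines, nodes start simultaneously but finish at different times.
Finishing includes announcing the output to the neighbors.

\begin{definition}
An algorithm is \emph{$(U,\kappa)$-fast} if, on every input with $N$ nodes and
for every integer $s\ge0$, at most $Nk^{-(s-U)/\kappa}$ nodes are unfinished
after $s$ rounds. The algorithm does not know $N$.
\end{definition}

Increasing $U$ or $\kappa$ preserves this property. A $(U,\kappa)$-fast
algorithm finishes everywhere within $U+\kappa\log_kN+1$ rounds.

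We combine subroutines by \emph{priority scheduling}. Each unfinished node has a
key in $[M]$ that never decreases. Time is divided into passes. A node is
\emph{active} in a pass if it is unfinished and has no unfinished neighbor with
a smaller key. Adjacent active nodes therefore have equal keys. For every key in
parallel, we run a procedure on the active nodes with that key. The procedure
\emph{fails} at a node if the node neither finishes nor increases its key.

\begin{lemma}[Scheduling Lemma]\label{lem:schedule}
Let $U\ge U_{\min}$ be an integer, let $2\le\kappa\le6$, and put
$\rho=k^{-U/\kappa}$. Suppose that the procedure takes $IU$ rounds and always
fails on at most a $\rho^{I-5}$ fraction of its input nodes. Then priority
scheduling, on any subgraph of $G$, is $\bigl(4IMU,(1+1/J)\kappa\bigr)$-fast.
\end{lemma}

A $(U,\kappa)$-fast algorithm that is stopped after $IU$ rounds meets this
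hypothesis.

\begin{proof}
Let $\Lambda=\rho^{-(I-5)}$. Give an unfinished node with key $i$ the weight
$\Lambda^{M-i}\ge1$, and let $\Phi$ be the total weight. Initially
$\Phi\le N\rho^{-IM}$.

Consider one pass. An unfinished inactive node has an unfinished neighbor that
is at least $\Lambda$ times heavier. So the inactive nodes have total weight at
most $\Delta\Phi/\Lambda$. The active nodes that fail have total weight at most
$\Phi/\Lambda$. After the pass, the other active nodes have total weight at most
$\Phi/\Lambda$. Since $\Delta+2\le k^{2m}\le\rho^{-1}$, the pass multiplies
$\Phi$ by at most $\rho^{I-6}$.

With two rounds for exchanging keys and outputs, a pass takes at most $(I+1)U$
rounds. Put $\kappa'=\kappa(I+1)/(I-6)=(1+1/J)\kappa\le2\kappa$. After $s$
rounds,
\[
 \Phi\le N\rho^{-IM}\rho^{(I-6)\left(\frac{s}{(I+1)U}-1\right)}
 \le N\rho^{-2IM}k^{-s/\kappa'}
 \le Nk^{-(s-4IMU)/\kappa'}.\qedhere
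\]
\end{proof}

\section{\texorpdfstring{Deterministic $\Delta$-Coloring
(Theorem~\ref{thm:det})}{Deterministic Delta-Coloring}}\label{sec:det}

We first solve a splitting problem by recursion. We then use it for list
coloring, and finally reduce $\Delta$-coloring to list coloring. Put
$\kappa_j=2(1+1/J)^j$. For $0\le j\le J$ we have $2\le\kappa_j<6$.

\subsection{Splitting into Sparse Classes}

In the \emph{$q$-splitting} problem, we are given a subgraph of $G$ and a real
upper bound $d>0$ on its degrees. Every node has a list of at least $q/2$ colors
from $[q]$, and it finishes by choosing one of them. At all times, the
monochromatic edges between finished nodes must form a $(5d/q)$-sparse graph.

\begin{lemma}\label{lem:split}
For $0\le j\le J-2$ and $q\le\min\{\Delta,k^{2^j}\}$, there is a
$(U_j,\kappa_j)$-fast algorithm for $q$-splitting, where
$U_{\min}\le U_j\le(k\log\Delta)^{O(j+1)}$.
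\end{lemma}

The case $j=J-2$ includes every $q\le\Delta$.

\begin{proof}
First compute $O(D^2)$ labels by Lemma~\ref{lem:known}(2). Each label induces
maximum degree at most $d_0=d/D$. A color in the list of $v$ is \emph{usable} if
at most $4d/q$ finished neighbors of $v$ have chosen it. The set of usable
colors only shrinks, and it always has size at least $q/2-q/4=q/4$.

\emph{Base case: $q\le D$.}
This includes $j=0$. Process the labels one at a time, and let every node choose
a usable color. A node has at most $4d/q$ neighbors of its color with earlier
labels, and at most $d_0\le d/q$ neighbors with its own label. The result is
$(5d/q)$-sparse, and all nodes finish in $O(D^2+\log^*\Delta)$ rounds.

\emph{Recursive case: $q>D$.}
Put
\[
 r=\Bigl\lfloor\sqrt{q/(32R^2)}\Bigr\rfloor\ge1,\qquad p=r^2R.
\]
Then $8Rp\le q/4$ and $r^2\ge q/(128R^2)$. Also $r\le\sqrt q$, so by induction
$r$-splitting has a $(U,\kappa)$-fast algorithm with $U=U_{j-1}$ and
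$\kappa=\kappa_{j-1}$. Put $\rho=k^{-U/\kappa}$.

Take the functions $[q]\to[p]$ from Lemma~\ref{lem:hash}, and identify $[p]$
with $[r]\times[R]\times[r]$. We use priority scheduling. The key of a node is
the pair of its label and the index of its usable set, in lexicographic order.
Keys never decrease, and there are $M=O(D^2R\log\Delta)$ of them.

In a pass, the active nodes with a given key induce maximum degree at most
$d_0$, and they share a hash function. A triple $(x,y,z)$ is \emph{allowed} for
$v$ if it is the image of a color that is usable for $v$ at the start of the
pass. At most $p/(4R)=r^2/4$ triples are not allowed. Call $x$ \emph{safe} for
$v$ if at most $r/2$ of these triples start with $x$. At least $r/2$ values of
$x$ are safe.

We run the following procedure and stop it after $IU$ rounds.
\begin{enumerate}
\item (\emph{Choose $x$.}) Run $r$-splitting with the safe values as lists. Its
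monochromatic edges form an $a$-sparse graph $F$, where $a=5d_0/r$. For
$i\in[I]$, let $S_i$ be the set of nodes that finish this step in rounds
$(i-1)U+1,\dots,iU$.

\item (\emph{Choose $y$.}) After round $iU$, the nodes of $S_i$ perform $I$
stages of $U$ rounds each. In each stage, those that have no class yet apply
Lemma~\ref{lem:layer} with $H=U-1$ to the subgraph of $F$ that they induce, and
announce the result. Let $S_{i,h}$ be the set of nodes classified in stage $h$.
A node of $S_{i,h}$ with class $c$ takes $y=(i,h,c)$. There are $I^2P=R$
possible values of $y$.

\item (\emph{Choose $z$.}) The nodes with a given pair $(x,y)$ lie in one set
$S_{i,h}$ and induce maximum degree at most $10k^2a$. After round $(i+h)U$, they
run $r$-splitting with the lists $\{z:(x,y,z)\text{ is allowed}\}$. These lists
have size at least $r/2$, because $x$ is safe.
\end{enumerate}
A node that completes all three steps finishes with a usable color that hashes
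to its triple. The other nodes discard their choices.

\emph{Sparsity.}
Suppose that two adjacent nodes choose the same color in the same pass. They
have the same key, hence the same hash function and the same triple. So their
edge is monochromatic in step (3). The instances of step (3) are node-disjoint,
and each has sparsity at most
\[
 \frac{5\cdot10k^2a}{r}=\frac{250k^2d}{Dr^2}
 \le\frac{32000k^2R^2}{D}\cdot\frac dq=\frac dq.
\]
Every other monochromatic edge is charged to the endpoint that finished later.
By usability, a node is charged at most $4d/q$ times. The total sparsity is
$5d/q$.

\emph{Failures in one pass.}
Let the procedure have $N$ input nodes, and define the sets $S_i$ and $S_{i,h}$
as if it were not stopped. Then $|S_i|\le N\rho^{i-2}$. A stage of step (2)
leaves at most a fraction $3k^{1-U}\le k^{-U/2}\le\rho$ of its nodes
unclassified. Therefore $|S_{i,h}|\le N\rho^{i+h-3}$.

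The nodes of $S_{i,h}$ have $(I-i-h)U$ rounds for step (3). The number of them
that do not complete it is at most
\[
 |S_{i,h}|\,\rho^{I-i-h-1}\le N\rho^{I-4}.
\]
This also holds when $i+h\ge I$, since then $\rho^{I-i-h-1}\ge1$. At most
$N\rho^{I-1}+N\rho^I$ nodes belong to none of the sets $S_{i,h}$. In total, the
procedure fails on at most $(I^2+2)N\rho^{I-4}\le N\rho^{I-5}$ nodes.

By Lemma~\ref{lem:schedule}, the algorithm is $(U_j,\kappa_j)$-fast with
$U_j=4IMU_{j-1}+O(\log^*\Delta)$. As $IM=\poly(k\log\Delta)$, the bound on $U_j$
follows.
\end{proof}

\subsection{Layered List Coloring}

In a \emph{$g$-layered instance}, the nodes of a subgraph of $G$ are partitioned
into layers $1,\dots,g$. The list of each node is longer than the number of its
neighbors in its own and earlier layers. The goal is a proper coloring from the
lists. The case $g=1$ is $(\deg+1)$-list coloring.

\begin{lemma}\label{lem:list}
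Given a proper $O(\Delta^2)$-coloring, $g$-layered instances with
$\poly(\Delta)$ possible colors can be solved by a deterministic
$(g\Gamma,6)$-fast algorithm, where $\Gamma=(k\log\Delta)^{O(\log2m)}$.
\end{lemma}

\begin{proof}
Truncate all lists to at most $\Delta+1$ colors. A color in the list of $v$ is
\emph{available} if no neighbor of $v$ has taken it.

\emph{Halving.}
We first describe a subroutine for a subgraph of maximum degree less than
$2\ell$ in which every node has at least $\ell$ available colors. A node
finishes the subroutine when it is colored or has fewer than $\ell$ available
colors.

Compute $O(D^2)$ labels, each inducing maximum degree at most $d=2\ell/D$. If
$\ell<8R$, then $d<1$, and we process the labels greedily, one at a time.
Otherwise, let $p=\lfloor\ell/(8R)\rfloor$, so that $\ell/(16R)\le p\le\Delta$.
Take the functions into $[p]$ from Lemma~\ref{lem:hash}. Use priority
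scheduling, where a key is the pair of the label and the index of the available
set.

Active nodes run $p$-splitting for $IU_{J-2}$ rounds. Their lists are the images
of their available sets, which have size at least $p/2$. We have
$5d/p\le160R/D<1/2$, and a graph with this sparsity has no edge. So each node
that obtains a value can take an available preimage of it, and the coloring
stays proper. By Lemmas~\ref{lem:split} and~\ref{lem:schedule}, halving is
$(U',\kappa_{J-1})$-fast for some $U_{\min}\le U'\le(k\log\Delta)^{O(J)}$.

\emph{The full algorithm.}
Use priority scheduling once more. An uncolored node in layer $i$ with $b$
available colors has the key $(i,-\lfloor\log b\rfloor)$. Keys never decrease,
and there are $O(g\log\Delta)$ of them.

While $v$ is uncolored, no neighbor in a later layer is active. Hence $v$ always
has more available colors than uncolored neighbors in its own and earlier
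layers. In particular, $b\ge1$. Moreover, the active nodes with a given key form
a valid input for halving, with $\ell=2^{\lfloor\log b\rfloor}$. We run halving
for $IU'$ rounds. A node that finishes it is colored or has a larger key. By
Lemma~\ref{lem:schedule}, the algorithm is
$(g(k\log\Delta)^{O(J)},\kappa_J)$-fast.
\end{proof}

\subsection{\texorpdfstring{The $\Delta$-Coloring Algorithm}{The Delta-Coloring
Algorithm}}\label{sec:reduce}

Let $G$ be $K_{\Delta+1}$-free, and let every list $L(v)$ have size $\Delta$. A
\emph{fork} $(x,y,z)$ consists of a node $x$, its \emph{base}, and two
non-adjacent neighbors $y,z$ of $x$, its \emph{tips}.

To \emph{activate} a fork, we color its tips so that they use at most one color
of $L(x)$. If $L(y)$ and $L(z)$ intersect, both tips take a common color.
Otherwise, one of the two lists has a color outside $L(x)$, and we use that
color. The base is then a $T$-node in the sense of \cite{GHKM}: it can be
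colored after all its neighbors.

We activate forks so that every uncolored node has a short uncolored path to a
$T$-node or a sink. We make no effort to optimize the constants.

\paragraph{Algorithm.}
\begin{enumerate}
\item (\emph{Choose centers.}) Compute a $1000$-ruling subset of $V$, whose
nodes are the \emph{centers}. Every node is within distance $\beta=O(m)$ of a
center. Put $t=4\beta+400$.

\item (\emph{Choose sinks.}) Compute a $(2t+2)$-ruling subset of the nodes that
are not $t$-rigid. Each selected node $u$ chooses a sink in $B(u,t)$. The chosen
sinks are disjoint and pairwise non-adjacent. Every node that is not $t$-rigid
is within distance $\sigma=O(m^3)$ of a chosen sink, where $\sigma\ge1$. Let $A$
be the set of all nodes within distance $\sigma$ of a chosen sink.

\item (\emph{Create forks.}) A center $v$ is \emph{inner} if
$B(v,386)\cap A=\emptyset$. An inner center is $t$-rigid. By
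Lemma~\ref{lem:expand}(1), it has at least $\Delta^{96}$ nodes at depth $384$.
It greedily selects $\Delta^9$ of them at pairwise distance at least $87$. This
is possible because one selection excludes at most $\Delta^{87}$ nodes. For each
selected node, it creates the fork given by Lemma~\ref{lem:expand}(2). Let $W$
be the set of the tips of all created forks.

\item (\emph{Form regions.}) For $u\notin W$, let $Q(u)$ be the ball of radius
$t+\beta$ around $u$ in $G-W$. Call $u$ \emph{remote} if $Q(u)$ contains neither
a center nor a node of $A$. In $G-W$, compute a $(2t+2\beta+1)$-ruling subset of
the remote nodes. The balls $Q(u)$ of the selected nodes are the \emph{regions}.
They are disjoint.

\item (\emph{Distribute the forks.}) Form a multihypergraph whose nodes are the
inner centers and the regions. Each fork is a hyperedge. It contains the center
that created it and every region adjacent to one of its tips. Assign distinct
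incident forks to all nodes by Lemma~\ref{lem:known}(4). Activate the forks
assigned to centers.

\item (\emph{Color the layers.}) Let $B_0$ consist of the nodes of the chosen
sinks and the bases of the activated forks. Let $B_i$ be the set of nodes at
distance $i$ from $B_0$ in the uncolored subgraph. Color
$\bigcup_{i\ge1}B_i$ as one layered instance, in which farther layers come
earlier.

\item (\emph{Color $B_0$.}) Color every chosen sink and every activated base.
\end{enumerate}

Bases of distinct forks have distance at least $85$. So a ball of radius $41$
contains tips of at most one fork, and the colors assigned in step (5) do not
conflict.

\begin{lemma}\label{lem:regions}
If $u$ is remote, then $Q(u)$ is adjacent to tips of at least $\Delta^9$ forks.
\end{lemma}

\begin{proof}
Suppose not. Then the set $W'$ of tips adjacent to $Q(u)$ has size less than
$2\Delta^9$. Since $u\notin A$, it is $t$-rigid. Consider its tree from
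Lemma~\ref{lem:expand}.

The root has at least three children, and $B(u,41)$ contains at most two tips.
So the subtree of some child has no tip down to depth $41$. It has at least
$\Delta^{10}>|W'|$ nodes at that depth, and their subtrees are disjoint. If one
of these subtrees contains a tip, then a tip of smallest depth in it belongs to
$W'$. Hence one of them contains no tip. This subtree has at least
$\Delta^{\beta+11}$ nodes, all within distance $t$ of $u$ in $G-W$.

From each of these nodes, take a path of length at most $\beta$ to a center. As
$u$ is remote, the path meets $W$, and its first tip belongs to $W'$. But at
most $|W'|\Delta^{\beta+1}<\Delta^{\beta+11}$ nodes lie within distance $\beta$
of $W'$. This is a contradiction.
\end{proof}

Thus every node of the hypergraph has degree at least $\Delta^9$, and we let it
keep exactly $\delta=\Delta^9$ incidences. As regions are disjoint, the rank is
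at most $r=2\Delta+1$. For all $\Delta\ge3$, we have $\delta/r\ge\Delta$ and
$\delta>320r\log r$. So both algorithms in Lemma~\ref{lem:known}(4) apply.

\begin{lemma}\label{lem:paths}
After step (5), every uncolored node has an uncolored path of length $O(m^3)$ to
$B_0$.
\end{lemma}

\begin{proof}
The set $A$ contains no tip, and a shortest path from a node of $A$ to the
chosen sinks stays in $A$. If a center $v$ is not inner, then $B(v,386)$ meets
$A$. This ball contains no tip, since tips lie within distance $386$ of other
centers. This proves the claim for $A$ and for the centers that are not inner.

Next, the tree path from an inner center to any of its bases $x$ avoids $W$.
Tips of other centers are too far away. Tips of this center have depth at least
$384$, so on the path they could only be $x$ or its parent. These two nodes are
not tips of the fork of $x$, and all other forks are too far away. An inner
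center thus reaches its activated base. Every base, and every uncolored tip,
reaches its center. A node outside $W$ that is not remote reaches a center or
$A$ by definition.

Finally, a remote node reaches a region by a path of length $O(m^3)$ in $G-W$.
The fork assigned to that region is not activated. The path continues through
the region to an uncolored tip of this fork.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tradeoff}, deterministic part]
Problem (1) follows from Lemma~\ref{lem:list} with $g=1$. For problem (2), run
the algorithm above. By Lemma~\ref{lem:paths}, step (6) has $g=O(m^3)$ layers,
and they contain all uncolored nodes outside $B_0$. A node of $B_i$ with $i\ge1$
has at least as many available colors as uncolored neighbors, and one of these
neighbors lies in $B_{i-1}$. So step (6) is a $g$-layered instance.

Activated bases are far from each other and lie outside $A$. The bases and sinks
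in step (7) are therefore pairwise non-adjacent and can be colored
independently. A base has a free color by activation, and so does a node of
degree less than $\Delta$. The remaining sinks can be colored by
Theorem~\ref{thm:gallai}, in $O(t)$ rounds.

Steps (1)--(4) and (7) take $O(m^3k+m\log^*n)$ rounds. A round in the hypergraph
takes $O(m)$ rounds in $G$, so step (5) takes $O(m\log_\Delta n)=O(\log_kn)$
rounds. Step (6) takes $g\Gamma+O(\log_kn)$ rounds, and the factor $g$ is
absorbed into $\Gamma$.

It remains to absorb the terms with $\log^*n$. We have
$m\log^*n\le m^2+(\log^*n)^2$. The last term is at most $k^2$ if
$k\ge\log^*n$, and it is $O(\log_k\log n)$ otherwise.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:det}]
Let $k=\lceil\Delta^\gamma\rceil$ for a constant $0<\gamma<1$. Then
$\log_kn\le\gamma^{-1}\log_\Delta n$ and $m\le\lceil1/\gamma\rceil$. Since
$\gamma\log(1/\gamma)\to0$ as $\gamma\to0$, a small enough $\gamma$ gives
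$\Gamma=O(\Delta^\varepsilon)$. The choice $k=\lceil\log\Delta\rceil$ gives the
second bound.

If $\Delta\le\log^cn$, take $\varepsilon=1/(2c)$. Then
$\Delta^\varepsilon\le\sqrt{\log n}=O(\log_\Delta n)$, and the lower bound of
\cite{CKP19} matches.
\end{proof}

\section{\texorpdfstring{Randomized $\Delta$-Coloring (Theorems~\ref{thm:main}
and~\ref{thm:large})}{Randomized Delta-Coloring}}\label{sec:rand}

Only steps (5) and (6) of the algorithm need to change. For step (6) we use the
shattering method of Barenboim, Elkin, Pettie, and Schneider \cite{BEPS16},
applied to all layers together.

\begin{lemma}\label{lem:shatter}
In $O(g^2\log\Delta)$ rounds, a $g$-layered instance can be partially colored so
that the uncolored nodes form a $g$-layered instance whose connected components
have size $O(\Delta^{g+2}\log n)$, w.h.p.
\end{lemma}

\begin{proof}
Process the layers in order. When its layer is reached, a node is
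\emph{eligible} if all its neighbors in earlier layers are colored. The eligible
nodes perform $s=\lceil Cg\log\Delta\rceil$ trials, for a large constant $C$. In
a trial, an uncolored eligible node proposes, with probability $1/2$, a
uniformly random available color. It keeps the color unless a neighbor proposed
it too. No node is colored while it has an uncolored neighbor in an earlier
layer, so the remainder is again a layered instance.

Call a node \emph{bad} if it was eligible and stays uncolored. Whatever happened
before, a trial colors an uncolored eligible node with probability at least
$1/4$. Within a trial, these events are independent for nodes at pairwise
distance at least $3$. So $b$ given nodes at such distances are all bad with
probability at most $(3/4)^{sb}$.

An uncolored node that is not bad has an uncolored neighbor in an earlier layer.
Hence every uncolored node is within distance $g-1$ of a bad node in its
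component. In a component, take a maximal set $X$ of bad nodes at pairwise
distance at least $3$ in $G$. Every node of the component is within distance
$g+1$ of $X$, so $X$ is connected in the power graph $G^{2g+3}$. If the
component has at least $b\Delta^{g+2}$ nodes, then $|X|\ge b$.

The graph $G^{2g+3}$ has at most $n(4\Delta^{2g+4})^b$ connected sets of size
$b$. For large $C$, such a component therefore exists with probability at most
\[
 n\bigl(4\Delta^{2g+4}(3/4)^s\bigr)^b\le n2^{-b}.
\]
Taking $b$ to be a large multiple of $\log n$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tradeoff}, randomized part]
To solve a $g$-layered instance, apply Lemma~\ref{lem:shatter}. Then run the
algorithm of Lemma~\ref{lem:list} on all remaining components in parallel. It
uses only the initial $O(\Delta^2)$-coloring to break symmetry, so its guarantee
applies to each component with $N=O(\Delta^{g+2}\log n)$. It finishes within
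$g\Gamma+O(gm+\log_k\log n)$ rounds.

With $g=1$, this solves problem (1). With $g=O(m^3)$, it performs step (6) for
problem (2). For step (5), the randomized algorithm in Lemma~\ref{lem:known}(4)
takes $O(m+m\log_\Delta\log n)=O(m+\log_k\log n)$ rounds. The other steps are
bounded as before.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:large} and
Corollary~\ref{cor:tight}]
Use the two choices of $k$ from the proof of Theorem~\ref{thm:det}. If
$\Delta\le(\log\log n)^c$ and $\varepsilon=1/(2c)$, then
$\Delta^\varepsilon=O(\log_\Delta\log n)$, and the lower bound of
\cite{BFH16,CKP19} matches.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

The known lower bounds for $\Delta$-coloring are tight for
$\Delta\le\poly\log n$ in the deterministic model, and for
$\Delta\le\poly\log\log n$ in the randomized model. The strongest natural
statement would be an $O(\log_\Delta\log n+\log^*n)$-round randomized algorithm
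for every $\Delta$. We neither prove nor refute this. We also do not obtain the
weaker bound $O(\log\log n)$ for every $\Delta$. Theorem~\ref{thm:large} gives
it only when $\log\log\Delta$ is at most a small constant times
$\sqrt{\log\log\log n}$.

The obstacle in our approach is the start-up time in Lemma~\ref{lem:split}. Each
level of the recursion nearly preserves the decay rate, but it multiplies the
start-up time by $\poly(k\log\Delta)$. A natural next question is whether
$\poly\log\Delta+O(\log\log n)$ rounds suffice.

\end{document}
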